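# The optimal $h^{1/2}$ error estimate for finite volume schemes on unstructured meshes, with or without noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that monotone finite volume schemes for multidimensional nonlinear scalar conservation laws with $BV$ data converge in $L^\infty_tL^1_x$ with order $h^{1/2}$ on general shape-regular polyhedral meshes. This order is optimal. The best previously known order, $h^{1/4}$, dates from 1994. We obtain the same strong order $1/2$ in the presence of a multiplicative Lipschitz noise. The main step improves the classical weak $BV$ inequality by a factor $h^{1/2}$, using a nonlocal entropy of the level sets of the numerical solution.

## 1. Introduction

Bauzet, Schmitz and Zimmermann [1] prove convergence of an upwind finite volume scheme for a diffusion–convection equation with multiplicative noise. They propose nonlinear fluxes $\mathbf v f(u)$ and degenerate diffusion as the next goal. Rates have since been obtained for $H^2$ data and nondegenerate diffusion [2, 3]. These works rely on the discrete $H^1$ bound that the diffusion provides.

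Without diffusion, the equation becomes

$$
du+\operatorname{div}f(t,x,u)\,dt=\beta(u)\,dt+g(u)\,dW,\qquad u(0)=u_0. \tag{1.1}
$$

The order of the finite volume method for (1.1) on unstructured meshes is a long-standing open problem, even for $\partial_tu+\operatorname{div}f(u)=0$.

**Known results.** Let $h$ be the mesh size and let $u_0\in BV$.

* On Cartesian grids, Kuznetsov [4] proved the $L^1$ error bound $O(h^{1/2})$. It is sharp for linear and for nonlinear fluxes [5, 6].
* On unstructured meshes, the best general bound is $O(h^{1/4})$. It is due to Cockburn–Coquel–LeFloch [7] and Vila [8], with extensions in [9, 10]; see also [11]. The loss comes from the absence of a total variation bound. For the upwind scheme such a bound can fail [12].
* For *linear* transport on unstructured meshes, the order $1/2$ was proved by Merlet and Vovelle [13]; see also [14, 15]. For nonlinear fluxes it was known under additional consistency conditions on the grid [16].
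* With noise, convergence on unstructured meshes was proved by Bauzet–Charrier–Gallouët [17] and Dotti–Vovelle [18]. I know of no earlier rate in that setting.

**What is new.** We prove the order $1/2$ for nonlinear fluxes and arbitrary monotone Lipschitz numerical fluxes, in every dimension, with or without noise. We assume no convexity of the flux and no quasi-uniformity of the mesh. For Lax–Friedrichs type fluxes on quasi-uniform meshes, we also obtain a uniform bound in $L^1_tBV_x$. We work on the torus, and also on $\mathbb R^d$ for the deterministic explicit scheme. Boundary conditions are not treated.

**The idea.** Let $\rho$ be a probability density proportional to $\mathrm e^{-|x|/\varepsilon}$, with $\varepsilon\approx\sqrt h$. Let $H(p)=-p\log p-(1-p)\log(1-p)$. We replace the total variation by

$$
\mathcal N(w)=\iint H\big(\rho*\mathbf 1_{\{w>\xi\}}(x)\big)\,d\xi\,dx .
$$

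For $BV$ data this is $O(\varepsilon)$. One step of the scheme consists of a transport stage followed by cell averaging. The transport stage increases $\mathcal N$ by a consistency error. We show that the averaging decreases $\mathcal N$ by any prescribed multiple of that error, up to a term that Gronwall's lemma can handle. The accumulated consistency error is therefore $O(\sqrt h)$, which is what Kuznetsov's argument needs.

The intermediate states in Section 3 go back to Harten, Lax and van Leer [19]. The level-set viewpoint is that of Brenier [20] and Lions–Perthame–Tadmor [21]. Absorbing consistency errors into numerical dissipation is also the principle of the linear proof in [13].

## 2. Setting and results

We consider two cases.

* **(T)** $\mathbb D=\mathbb R^d/\mathbb Z^d$, and $W$ is a real Brownian motion. Functions and meshes are identified with periodic ones on $\mathbb R^d$. Sums over cells or faces run over one period. Convolutions are taken on $\mathbb R^d$.
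* **(R)** $\mathbb D=\mathbb R^d$ and $g=\beta=0$.

We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb D)$ and $TV(v)=|Dv|(\mathbb D)$.

### The equation

We assume the following for some $L\ge1$.

**(A1)** $f(t,x,r)=\int_0^ra(t,x,\xi)\,d\xi$, where $|a|\le L$, $\operatorname{div}_xa=0$, and $a$ is $L$-Lipschitz in each variable.

**(A2)** $g$ and $\beta$ are $L$-Lipschitz, $|g(0)|,|\beta(0)|\le L$, and
$$
(|g(\xi)|+|\beta(\xi)|)\,|a(t,x,\xi)-a(t,x,\xi')|\le L|\xi-\xi'| .
$$

**(A3)** $u_0\in BV(\mathbb D)\cap L^\infty(\mathbb D)$ is deterministic.

After enlarging $L$, the last inequality in (A2) is automatic if $g$ and $\beta$ are bounded. It is also automatic if $f$ is linear in $u$, as in [1]. When $g=\beta=0$, the maximum principle shows that the hypotheses on the exact and numerical fluxes are needed only on $[\inf u_0,\sup u_0]$. Thus all smooth fluxes $f(u)$ are covered.

In case (R), $u$ is the Kružkov entropy solution [22]. In case (T), let $u^\nu$ be the variational solution [23] of (1.1) with $\nu\Delta u\,dt$ added on the right. We define
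$$
u=\lim_{\nu\to0}u^\nu\quad\text{in }C([0,T];L^1(\Omega\times\mathbb D)).
$$
This is the usual construction of the stochastic entropy solution [24, 25, 26]. Our proof also shows that the limit exists.

### The mesh

The mesh is a locally finite partition into polyhedral cells $K$ of diameter $h_K\le h\le1$. The boundary of each cell consists of finitely many flat faces $\sigma=K|K'$, each shared with one neighbour $K'$. The outer unit normal is $\mathbf n_{K,\sigma}$. Our only regularity assumption is

$$
h_K\,|\partial K|\le\Gamma\,|K|\qquad\text{for all }K. \tag{2.1}
$$

A *grid function* $w$ has a constant value $w_K$ on each cell $K$.

### The scheme

Let $\tau=T/N$ and $t_n=n\tau$. Let $a^n$ be the time average of $a$ over $[t_n,t_{n+1}]$. The numerical fluxes $F^n_{K,\sigma}(r,r')$ are nondecreasing in $r$, nonincreasing in $r'$, and $\Lambda|\sigma|$-Lipschitz in each variable, where $\Lambda\ge1$. They are conservative and consistent:

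$$
F^n_{K,\sigma}(r,r')=-F^n_{K',\sigma}(r',r),\qquad
F^n_{K,\sigma}(r,r)=\int_0^r\!\!\int_\sigma a^n(x,\xi)\cdot\mathbf n_{K,\sigma}\,dx\,d\xi .
$$

The upwind, Godunov, Engquist–Osher and Lax–Friedrichs fluxes are examples. For a grid function $w$, put

$$
D_{K,\sigma}=F^n_{K,\sigma}(w_K,w_K)-F^n_{K,\sigma}(w_K,w_{K'}),\qquad
V_n(w)=\sum_Kh_K\sum_{\sigma\subset\partial K}|D_{K,\sigma}|,
$$

$$
(A_nw)_K=-\frac1{|K|}\sum_{\sigma\subset\partial K}F^n_{K,\sigma}(w_K,w_{K'})=\frac1{|K|}\sum_{\sigma\subset\partial K}D_{K,\sigma}.
$$

The last equality uses $\operatorname{div}a^n=0$. Let $U^0$ consist of the cell averages of $u_0$, and set

$$
U^{n+1}=U^n+\tau A_nU^{n+\iota}+\tau\beta(U^n)+g(U^n)(W_{t_{n+1}}-W_{t_n}). \tag{2.2}
$$

For the **explicit scheme**, $\iota=0$, we impose the usual strict CFL condition: for some $\theta\in(0,\frac12)$,

$$
2\Lambda\tau|\partial K|\le(1-2\theta)|K|\qquad\text{for all }K. \tag{2.3}
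$$

The divergence theorem gives $d|K|\le h_K|\partial K|$, so (2.3) implies $\tau\le h_K$.

The **implicit scheme**, $\iota=1$, is considered in case (T). It needs no CFL condition, and for it we set $\theta=\frac14$.

### Results

Throughout, $C$ and $\tau_0\in(0,1]$ denote constants depending only on $d,T,L,\Gamma,\theta$ and on upper bounds for $TV(u_0)$ and $\|u_0\|_2$. They do not depend on $\Lambda$. We assume $\tau\le\tau_0$.

**Theorem 1 (strong $BV$ inequality).**
$$
\sum_{n=0}^{N-1}\tau\,\mathbb E\,V_n(U^{n+\iota})\le C\Lambda h .
$$

For fixed $\Lambda$, the classical weak $BV$ inequality [11] bounds this sum by $O(\sqrt h)$.

**Theorem 2 (optimal error estimate).** For $0\le n\le N$ and $t\in[0,T]$ with $|t-t_n|\le\tau$,
$$
\mathbb E\,\|u(t)-U^n\|_1\le C\,(\Lambda h+\tau)^{1/2}.
$$
In particular, the explicit scheme has error at most $C(\Lambda h)^{1/2}$.

By [5, 6], the exponent cannot be improved.

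**Corollary 3.** Suppose that $h_K\ge c_0h$ for all $K$, where $c_0>0$.

(a) Suppose that $|F^n_{K,\sigma}(r,r)-F^n_{K,\sigma}(r,r')|\ge c_0\Lambda|\sigma||r-r'|$. This holds for a Lax–Friedrichs flux whose viscosity exceeds the maximal wave speed by a fixed factor. Then
$$
\sum_n\tau\,\mathbb E\,TV(U^{n+\iota})\le Cc_0^{-2}.
$$

(b) Add a diffusion term $\kappa\Delta u$, $\kappa>0$, to the implicit scheme. Discretize it as in [1] by the two-point flux $\kappa|\sigma|(r-r')/d_\sigma$, where $c_0h\le d_\sigma\le2h$. Then
$$
\sum_n\tau\,\mathbb E\,TV(U^{n+1})\le C'\Big(1+\frac h\kappa\Big),\qquad
\mathbb E\|u(t_n)-U^n\|_1\le C'(h+\tau+\kappa)^{1/2}.
$$
Here $u$ solves the inviscid equation (1.1), and $C'$ is independent of $h,\tau,\kappa$.

*Proof.* In (a), $V_n(w)\ge2c_0^2\Lambda h\,TV(w)$. In (b), the total flux satisfies our hypotheses with $\Lambda$ replaced by $\Lambda+\kappa/(c_0h)$. Its convective and diffusive parts contribute to $D_{K,\sigma}$ with the same sign, so $V_n(w)\ge c_0\kappa\,TV(w)$. Apply Theorems 1 and 2. ∎

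## 3. One step of the scheme

Call a step $s\in(0,2\tau]$ *admissible* if $2\Lambda s|\partial K|\le(1-\theta)|K|$ for all $K$. Under (2.3), both $\tau$ and $\tau/(1-\theta)$ are admissible. In case (T), every sufficiently small $s$ is admissible.

For admissible $s$, the map $w\mapsto w+sA_nw$ is monotone and conservative, hence nonexpansive in $L^1$ [27]. This has two consequences.

First, the implicit equation $w-\tau A_nw=v$ has a unique solution, which depends Lipschitz continuously on $v$. Indeed, it is the fixed point equation of the strict contraction
$$
w\mapsto\frac{sv+\tau(w+sA_nw)}{s+\tau}.
$$

Second, in case (R) we may assume that $u_0$ has compact support. The general case follows by cutting off $u_0$, since both the scheme and the equation are nonexpansive in $L^1$. **In case (R), all grid functions below have bounded support.**

To pass from explicit to implicit steps, we use the following inequality, valid for every convex functional $\Psi$:

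$$
\Psi(w)-\Psi(w-\tau A_nw)\le\frac\tau s\big[\Psi(w+sA_nw)-\Psi(w)\big]. \tag{3.1}
$$

Fix $n$, an admissible $s$ and a grid function $w$. Set

$$
\bar w=w+sA_nw,\quad \lambda_\sigma=2\Lambda|\sigma|,\quad
w_{K,\sigma}=w_K+\frac{D_{K,\sigma}}{\lambda_\sigma},\quad
p_{K,\sigma}=\frac{s\lambda_\sigma}{|K|},\quad p_K=\sum_{\sigma\subset\partial K} p_{K,\sigma}.
$$

Then $p_K\le1-\theta$, and $w_{K,\sigma}$ lies between $w_K$ and $(w_K+w_{K'})/2$.

We use $\mathsf P$ and $\mathsf E$ for auxiliary randomness unrelated to $W$. In the cell $K$, draw the face $\sigma$ with probability $p_{K,\sigma}$ and set $X_K=w_{K,\sigma}$. With probability $1-p_K$, draw no face and set $X_K=w_K$. Then

$$
\bar w_K=\mathsf EX_K .
$$

Finally, with $h_\sigma=\operatorname{diam}\sigma$, let
$$
R(w)=\sum_{\sigma=K|K'}h_\sigma|\sigma|\,|w_K-w_{K'}|.
$$

**Lemma 4 (entropy inequality).** Let $I=[\min w,\max w]$ and $c\in I$, with $c=0$ in case (R). Let $\phi:\mathbb D\times I\to\mathbb R$ be $\ell$-Lipschitz in $x$ and nondecreasing in $\xi$. Let $\phi_K(\xi)$ be its mean over $K$. Then

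$$
\sum_K|K|\,\mathsf E\!\int_{w_K}^{X_K}\!\phi_K\,d\xi
\le s\left[\int_{\mathbb D}\int_c^{w(x)}\!a^n\cdot\nabla_x\phi\,d\xi\,dx+\ell V_n(w)+\ell LhR(w)\right].
$$

*Proof.* The left side equals $s\sum_K\sum_\sigma\lambda_\sigma\int_{w_K}^{w_{K,\sigma}}\phi_K\,d\xi$. Let $\phi_\sigma$ be the mean of $\phi$ over $\sigma$. Since $|\phi_K-\phi_\sigma|\le\ell h_K$, replacing $\phi_K$ by $\phi_\sigma$ costs at most $s\ell V_n(w)$.

Fix $\sigma=K|K'$ with $r=w_K\le r'=w_{K'}$. Write $F=F^n_{K,\sigma}$ and $\bar f(\xi)=F(\xi,\xi)$. On $[r,r']$ define

$$
m(\xi)=\bar f(\xi)-F(r,r')-\lambda_\sigma(w_{K,\sigma}-\xi)_+-\lambda_\sigma(\xi-w_{K',\sigma})_+ .
$$

Then $m(r)=m(r')=0$. Since $|\bar f'|\le\lambda_\sigma$, the function $m$ is nondecreasing on $[r,w_{K,\sigma}]$ and nonincreasing on $[w_{K',\sigma},r']$. Between these intervals it is nonnegative, by monotonicity of $F$. Hence $m\ge0$, and $\int\phi_\sigma m'\,d\xi=-\int m\,d\phi_\sigma\le0$. This says that

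$$
\lambda_\sigma\int_{w_K}^{w_{K,\sigma}}\phi_\sigma\,d\xi+\lambda_\sigma\int_{w_{K'}}^{w_{K',\sigma}}\phi_\sigma\,d\xi\le\int_{w_{K'}}^{w_K}\phi_\sigma\bar f'\,d\xi .
$$

Choose $x_\sigma\in\sigma$. Since $\sigma$ is flat,

$$
\Big|\phi_\sigma\bar f'-\int_\sigma\phi\,a^n\cdot\mathbf n_{K,\sigma}\Big|
=\Big|\int_\sigma(\phi-\phi_\sigma)\big(a^n-a^n(x_\sigma,\xi)\big)\cdot\mathbf n_{K,\sigma}\Big|\le\ell Lh_\sigma^2|\sigma| .
$$

So, up to an error at most $\ell LhR(w)$, the sum over all faces is bounded by
$$
\sum_K\int_c^{w_K}\!\!\int_{\partial K}\phi\,a^n\cdot\mathbf n\,dx\,d\xi .
$$
The divergence theorem and $\operatorname{div}a^n=0$ finish the proof. ∎

## 4. A measure of dispersion

For a bounded random variable $Y$, define

$$
S(Y)=\int_{\mathbb R}H\big(\mathsf P(Y>\xi)\big)\,d\xi .
$$

In statistics this is called the cumulative paired entropy [28].

**Lemma 5.** $S$ is a seminorm that vanishes on constants. If $k_0$ is a median of $Y$, $k\in\mathbb R$ and $q>1$, then
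$$
\mathsf E|Y-k_0|\le S(Y)\le C_q\,(\mathsf E|Y-k|^q)^{1/q}.
$$

*Proof.* Direct integration gives $H(p)=\int_0^1\frac{\min(p,t)-pt}{t(1-t)}\,dt$. Moreover,

$$
\int_{\mathbb R}\big[\min(\mathsf P(Y>\xi),t)-t\,\mathsf P(Y>\xi)\big]d\xi
=\min_{k}\big\{tk+\mathsf E(Y-k)_+\big\}-t\,\mathsf EY .
$$

To check this, add a constant so that $Y\ge0$. Then use $tk+\mathsf E(Y-k)_+=\int_0^kt\,d\xi+\int_k^\infty\mathsf P(Y>\xi)\,d\xi$ for $k\ge0$.

The expression in braces is jointly convex and positively homogeneous in $(Y,k)$. Hence $S$ is convex and positively homogeneous. It is even because $H(p)=H(1-p)$.

The lower bound follows from $H(p)\ge\min(p,1-p)$. For the upper bound, let $p=\mathsf P(Y>\xi)$. Then
$$
\min(p,1-p)\le\min\big(1,\ |\xi-k|^{-q}\,\mathsf E|Y-k|^q\big).
$$
Use $H(p)\le C_\gamma\min(p,1-p)^\gamma$ with $1/q<\gamma<1$, and integrate in $\xi$. ∎

The next lemma is the key estimate. It measures how much conditional averaging decreases $S$.

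**Lemma 6 (gain from averaging).** Suppose that $X$ and $Y=\mathsf E[X\mid\mathcal G]$ take finitely many values. Let $Z$ be a random variable with $0\le Z\le\alpha$ and $\mathsf E[Z\mid\mathcal G]\le\mu$, where $\alpha,\mu$ are constants. Then

$$
S(Y)+\tfrac12\,\mathsf E\big[Z|X-Y|\big]\le\big(1+4\alpha\mu\,\mathrm e^{2\alpha}\big)\,S(X).
$$

*Proof.* Let $[m,M]$ be the smallest interval containing $X$ almost surely. We may assume $m<M$. For $t\in[0,1]$, set

$$
P_t(\xi)=(1-t)\,\mathsf P(Y>\xi)+t\,\mathsf P(X>\xi),\qquad G(t)=\int_m^MH(P_t)\,d\xi .
$$

The function $G$ is continuous and concave. For $0<t<1$, the function $H'(P_t(\xi))$ is bounded and nondecreasing on $(m,M)$. By the conditional Jensen inequality,

$$
G'(t)=\mathsf E\int_Y^XH'(P_t(\xi))\,d\xi\ge0 .
$$

Therefore

$$
G(\tfrac12)\le S(X),\qquad \tfrac12G'(\tfrac12)\le G(\tfrac12)-G(0)\le S(X)-S(Y). \tag{4.1}
$$

Write $P=P_{1/2}$ and $J=H'(P)=\log\frac{1-P}P$. Put $j(y)=\frac12(J(y-)+J(y+))$ for $m<y<M$, and $j(m)=j(M)=0$. Note that $X=Y$ almost surely on $\{Y\in\{m,M\}\}$.

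Let $\mathcal B_\xi$ be the event that $\xi$ lies strictly between $X$ and $Y$. Since $\mathsf E[j(Y)(X-Y)]=0$ and $J$ is nondecreasing,

$$
G'(\tfrac12)=\mathsf E\int_Y^X\big(J(\xi)-j(Y)\big)d\xi=\int_m^M\mathsf E\big[\mathbf 1_{\mathcal B_\xi}|J(\xi)-j(Y)|\big]\,d\xi .
$$

Consider the $\mathcal G$-measurable event
$$
\mathcal C_\xi=\{m<Y<M,\ Y\ne\xi,\ |J(\xi)-j(Y)|<\alpha\}.
$$
Almost surely, $Z\mathbf 1_{\mathcal B_\xi}\le\mathbf 1_{\mathcal B_\xi}|J(\xi)-j(Y)|+Z\mathbf 1_{\mathcal C_\xi}$. Integrating gives

$$
\mathsf E\big[Z|X-Y|\big]\le G'(\tfrac12)+\mu\int_m^M\mathsf P(\mathcal C_\xi)\,d\xi . \tag{4.2}
$$

Let $y$ be a value taken by $Y$ on $\mathcal C_\xi$. The two numbers $J(y\pm)-J(\xi)$ are both nonnegative or both nonpositive. Their mean has modulus less than $\alpha$, so each has modulus less than $2\alpha$. Also,
$$
\mathsf P(Y=y)\le2\big(P(y-)-P(y+)\big),
$$
and the intervals $(P(y+),P(y-))$ are disjoint for distinct $y$.

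Now $P=\varsigma(J)$, where $\varsigma(z)=1/(1+\mathrm e^z)$. We have $|\varsigma'|=\varsigma(1-\varsigma)$, and $\log|\varsigma'|$ is $1$-Lipschitz. Summing over $y$ yields

$$
\mathsf P(\mathcal C_\xi)\le2\big[\varsigma(J(\xi)-2\alpha)-\varsigma(J(\xi)+2\alpha)\big]
\le8\alpha\mathrm e^{2\alpha}P(\xi)(1-P(\xi))\le8\alpha\mathrm e^{2\alpha}H(P(\xi)).
$$

Insert this in (4.2) and use (4.1). ∎

## 5. Proof of Theorem 1

Fix any $\varepsilon\ge\sqrt{\Lambda h}$. In particular $h\le\varepsilon$. Let $\rho(z)=c_d\varepsilon^{-d}\mathrm e^{-|z|/\varepsilon}$ have integral one. Then

$$
|\nabla\rho|\le\frac\rho\varepsilon,\qquad\int|z|\rho=d\varepsilon,\qquad\int\mathrm e^{|z|/(2\varepsilon)}\rho=2^d,\qquad
\rho(z)\le\mathrm e\,\rho(z')\ \text{ if }|z-z'|\le h. \tag{5.1}
$$

Let $\zeta$ be a random vector with density $\rho$. For a grid function $w$, define

$$
P_w(x,\xi)=\rho*\mathbf 1_{\{w>\xi\}}(x),\qquad
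\mathcal N(w)=\int_{\mathbb D}S\big(w(x-\zeta)\big)\,dx=\int_{\mathbb D}\int_{\mathbb R}H(P_w)\,d\xi\,dx .
$$

In case (R) this is finite, because $\min(P_w,1-P_w)$ decays exponentially in $x$. By Lemma 5, $\mathcal N$ is a seminorm.

**Lemma 7.**

(a) In case (T), $\mathcal N(\psi(w))\le\int_{\mathbb D}\int_{\mathbb R}|\psi'(\xi)|H(P_w)\,d\xi\,dx$ for every Lipschitz function $\psi$.

(b) $R(w)\le\mathrm e\,\Gamma\,\mathcal N(w)$.

(c) $\mathcal N(U^0)+\|U^0-u_0\|_1\le C\varepsilon$.

*Proof.* (a) Let $r_0<\dots<r_k$ be the values of $w$. Then
$$
\psi(w)=\psi(r_0)+\sum_{i<k}\big(\psi(r_{i+1})-\psi(r_i)\big)\mathbf 1_{\{w>r_i\}}.
$$
Apply the triangle inequality for $\mathcal N$.

(b) Let $k(x)$ be the smallest median of $w(x-\zeta)$. For $x_\sigma\in\sigma=K|K'$,

$$
|w_K-w_{K'}|\le\int_{\mathbb R^d}\rho(x-x_\sigma)\big(|w_K-k(x)|+|w_{K'}-k(x)|\big)\,dx .
$$

By (5.1), $\rho(x-x_\sigma)\le\mathrm e|K|^{-1}\int_K\rho(x-y)\,dy$, and likewise for $K'$. Multiply by $h_\sigma|\sigma|$, sum over faces, and use (2.1). This gives
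$$
R(w)\le\mathrm e\Gamma\int_{\mathbb D}\mathsf E|w(x-\zeta)-k(x)|\,dx .
$$
Conclude with Lemma 5.

(c) Take $q=1+1/d$ and fix $x$. Let $B_j$ be the ball with centre $x$ and radius $j\varepsilon$, and let $k$ be the mean of $u_0$ on $B_1$. The Sobolev–Poincaré inequality for $BV$ functions on $B_j$ gives

$$
\Big(\varepsilon^{-d}\int_{B_j}|u_0-k|^q\Big)^{1/q}\le Cj^{d+1}\varepsilon^{1-d}|Du_0|(B_j).
$$

Jensen's inequality on each cell and (5.1) give $\mathsf E|U^0(x-\zeta)-k|^q\le\mathrm e\,\mathsf E|u_0(x-\zeta)-k|^q$. By Lemma 5 and a decomposition into annuli,

$$
S\big(U^0(x-\zeta)\big)\le C\sum_{j\ge1}\mathrm e^{-j/q}j^{d+1}\varepsilon^{1-d}|Du_0|(B_j).
$$

Since $\int_{\mathbb D}|Du_0|(B_j)\,dx\le C(j\varepsilon)^d\,TV(u_0)$, we get $\mathcal N(U^0)\le C\varepsilon$.

Next let $v=\rho*u_0$. Then $\|u_0-v\|_1\le d\varepsilon\,TV(u_0)$, and $|v(x)-v(y)|\le\mathrm eh\,(\rho*|Du_0|)(x)$ for $|x-y|\le h$. Cell averaging is nonexpansive in $L^1$. Hence $\|U^0-u_0\|_1\le(2d\varepsilon+\mathrm eh)\,TV(u_0)$. ∎

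**Proposition 8.** For every admissible $s$ and every grid function $w$,

$$
\mathcal N(w+sA_nw)+\frac s\varepsilon V_n(w)\le(1+Cs)\,\mathcal N(w).
$$

*Proof.* Assume that $m=\min w<M=\max w$, since otherwise there is nothing to prove. Take $\zeta$ independent of the face draws of Section 3. For fixed $x$, let $\mathsf K$ be the cell containing $x-\zeta$, and let $X^x=X_{\mathsf K}$. Set

$$
\mathcal N^*=\int_{\mathbb D}S(X^x)\,dx .
$$

**Step 1: transport.** We show that

$$
\mathcal N^*\le(1+Cs)\,\mathcal N(w)+\frac{2s}\varepsilon V_n(w). \tag{5.2}
$$

We have $\mathsf P(X^x>\xi)=\rho*\chi^*(\cdot,\xi)(x)$, where $\chi^*(y,\xi)=\mathsf P(X_K>\xi)$ for $y\in K$. Only levels $\xi\in(m,M)$ contribute to $\mathcal N^*$ and $\mathcal N(w)$.

For these levels $0<P_w<1$. Applying (5.1) to the level set and to its complement gives $|\nabla P_w|\le\min(P_w,1-P_w)/\varepsilon$. Hence

$$
|\nabla H'(P_w)|=\frac{|\nabla P_w|}{P_w(1-P_w)}\le\frac2\varepsilon . \tag{5.3}
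$$

Thus $\phi=\rho*H'(P_w)$ is $2/\varepsilon$-Lipschitz in $x$. In $\xi$ it is a nondecreasing step function, which we extend to $[m,M]$ by one-sided limits. By concavity of $H$ and evenness of $\rho$,

$$
\mathcal N^*-\mathcal N(w)\le\int_m^M\!\!\int_{\mathbb D}H'(P_w)\;\rho*\big(\chi^*-\mathbf 1_{\{w>\xi\}}\big)\,dx\,d\xi
=\sum_K|K|\,\mathsf E\!\int_{w_K}^{X_K}\!\phi_K\,d\xi .
$$

By Lemma 4, Lemma 7(b) and $h\le\varepsilon$, it remains to prove

$$
\int_{\mathbb D}\int_c^{w(x)}a^n\cdot\nabla\phi\,d\xi\,dx\le C\mathcal N(w). \tag{5.4}
$$

Fix $\xi\in(m,M)$. Let $\Sigma=\{w>\xi\}$ if $\xi\ge c$, and $\Sigma=\{w\le\xi\}$ otherwise. In case (R), $\Sigma$ is bounded. Put $p=\rho*\mathbf 1_\Sigma$. Since $H'(1-p)=-H'(p)$, the contribution of the level $\xi$ to (5.4) is, in both cases,

$$
\int_{\mathbb D}\rho*(a^n\mathbf 1_\Sigma)\cdot\nabla H'(p)\,dx .
$$

Write $\rho*(a^n\mathbf 1_\Sigma)=(\rho*a^n)\,p+\mathbf r$. The first term contributes zero. Indeed, $p\nabla H'(p)=\nabla\log(1-p)$, the field $\rho*a^n$ is bounded and divergence free, and $\log(1-p)\in W^{1,1}(\mathbb D)$.

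The remainder is

$$
\mathbf r(x)=\int_\Sigma\rho(x-y)\big(a^n(y,\xi)-\rho*a^n(x,\xi)\big)\,dy .
$$

It also equals minus the same integral over $\Sigma^c$. Let $\Sigma'$ be whichever of these two sets has $\rho(x-\cdot)$-mass $p'=\min(p,1-p)$. Jensen's inequality and (5.1) give

$$
\exp\Big(\frac1{p'}\int_{\Sigma'}\frac{|x-y|}{2\varepsilon}\rho(x-y)\,dy\Big)\le\frac{2^d}{p'} .
$$

Since $|a^n(y,\xi)-\rho*a^n(x,\xi)|\le L(|x-y|+d\varepsilon)$, we obtain

$$
|\mathbf r|\le L\varepsilon p'\big(d+2\log(2^d/p')\big)\le C\varepsilon H(p)=C\varepsilon H(P_w).
$$

Together with (5.3), this proves (5.4), and hence (5.2).

**Step 2: averaging.** Put $b=10/\theta$. We apply Lemma 6 to $X=X^x$, with $\mathcal G$ generated by $\mathsf K$. Then $Y=\bar w(x-\zeta)$. Let $Z=bh_{\mathsf K}/\varepsilon$ if a face is drawn in $\mathsf K$, and $Z=0$ otherwise.

By (2.1), $h_Kp_K\le2\Gamma\Lambda s$. We may therefore take

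$$
\alpha=\frac{bh}\varepsilon\le b,\qquad\mu=\frac{2b\Gamma\Lambda s}\varepsilon .
$$

Because $\varepsilon^2\ge\Lambda h$, we have $\alpha\mu\le2b^2\Gamma s$.

Since $|\bar w_K-w_K|\le\sum_\sigma p_{K,\sigma}|w_{K,\sigma}-w_K|$, the triangle inequality gives

$$
\sum_\sigma p_{K,\sigma}|w_{K,\sigma}-\bar w_K|\ge(1-p_K)\sum_\sigma p_{K,\sigma}|w_{K,\sigma}-w_K|\ge\frac{\theta s}{|K|}\sum_\sigma|D_{K,\sigma}| .
$$

Hence $\int_{\mathbb D}\mathsf E[Z|X-Y|]\,dx\ge b\theta sV_n(w)/\varepsilon$. Integrating Lemma 6 in $x$ yields

$$
\mathcal N(\bar w)+\frac{5s}\varepsilon V_n(w)\le(1+C_1s)\,\mathcal N^*,\qquad C_1=8b^2\Gamma\mathrm e^{2b}.
$$

Choose $\tau_0\le1/(2C_1)$, so that $1+C_1s\le2$. By (5.2), the right side is at most $(1+Cs)\mathcal N(w)+4sV_n(w)/\varepsilon$. The proposition follows. ∎

**Proof of Theorem 1.** For $\vartheta\in\{\theta,1\}$, let

$$
\psi^\vartheta(r)=r+\vartheta^{-1}\big(\tau\beta(r)+g(r)(W_{t_{n+1}}-W_{t_n})\big).
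$$

For almost every $\xi$,
$$
\mathbb E|(\psi^\vartheta)'(\xi)|^2=\big(1+\tau\beta'(\xi)/\vartheta\big)^2+\tau g'(\xi)^2/\vartheta^2\le1+C\tau .
$$
The random function $\psi^\vartheta$ is independent of $U^n$. Lemma 7(a) therefore gives

$$
\mathbb E\,\mathcal N(\psi^\vartheta(U^n))\le(1+C\tau)\,\mathbb E\,\mathcal N(U^n).
$$

In case (R) this is trivial, since $\psi^\vartheta$ is the identity.

For the explicit scheme, take $s=\tau/(1-\theta)$ and write
$$
U^{n+1}=(1-\theta)(U^n+sA_nU^n)+\theta\,\psi^\theta(U^n).
$$
Apply the convexity of $\mathcal N$ and Proposition 8. For the implicit scheme, write $U^{n+1}-\tau A_nU^{n+1}=\psi^1(U^n)$, and apply (3.1) and Proposition 8. In both cases, for $\tau_0$ small,

$$
\mathbb E\,\mathcal N(U^{n+1})+\frac\tau\varepsilon\,\mathbb E\,V_n(U^{n+\iota})\le(1+C\tau)\,\mathbb E\,\mathcal N(U^n).
$$

Gronwall's lemma and Lemma 7(c) give

$$
\max_n\mathbb E\,\mathcal N(U^n)+\frac1\varepsilon\sum_n\tau\,\mathbb E\,V_n(U^{n+\iota})\le C\varepsilon
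\qquad\text{for every }\varepsilon\ge\sqrt{\Lambda h}. \tag{5.5}
$$

Take $\varepsilon=\sqrt{\Lambda h}$. ∎

## 6. Proof of Theorem 2

We now use Kuznetsov's doubling of variables, arranged so that the noise causes no loss of order. Set $\varepsilon=(\Lambda h+\tau)^{1/2}$.

In case (T), fix $0<\nu\le\tau^2$. Until the last paragraph of the proof, **$u$ denotes $u^\nu$**, and all constants are independent of $\nu$. In case (R), $u$ is the entropy solution.

For $t\in[t_n,t_{n+1}]$, put

$$
\psi_t(r)=r+(t-t_n)\beta(r)+g(r)(W_t-W_{t_n}).
$$

### 6.1. Bounds on the exact and discrete solutions

**Lemma 9.** For $t\in[t_n,t_{n+1}]$,

$$
\mathbb E\big[TV(u(t))+\|u(t)\|_2^2\big]\le C,\qquad
\mathbb E\|u(t)-\psi_t(u(t_n))\|_1\le C\tau .
$$

In particular, $\mathbb E\|u(t)-u(t_n)\|_1\le C\sqrt\tau$.

*Proof.* In case (R), these are the classical $BV$, $L^2$ and time-Lipschitz bounds for entropy solutions [22, 10, 11]. Consider case (T).

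*Energy.* Since $\operatorname{div}_xa=0$, we have $\int f(t,x,u)\cdot\nabla u\,dx=0$. Itô's formula gives
$$
\sup_t\mathbb E\|u(t)\|_2^2+\nu\,\mathbb E\int_0^T\|\nabla u\|_2^2\,dt\le C.
$$

*Total variation* (compare [25]). For $\delta>0$, let $\eta_\delta$ be an even convex $C^2$ function with
$$
\eta_\delta(0)=0,\qquad 0\le\eta_\delta''\le2/\delta,\qquad\eta_\delta'(r)=\operatorname{sgn}r\ \text{ for }|r|\ge\delta .
$$
The translate $u_z=u(t,\cdot+z)$ solves the same equation as $u$, with an extra drift of $L^1$ norm at most $L|z|\,\|\nabla u\|_1$.

Apply Itô's formula [29, Appendix A] to $\int\eta_\delta(u_z-u)\,dx$. The viscous term is nonpositive, and the Itô correction is at most $L^2\delta$. The flux term is at most
$$
2L\int_{\{0<|u_z-u|\le\delta\}}|\nabla(u_z-u)|\,dx ,
$$
whose expected time integral tends to zero with $\delta$. The $\beta$ term is at most $L|z|\,\|\nabla u\|_1$. Therefore

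$$
\mathbb E\|u_z(t)-u(t)\|_1\le|z|\Big(TV(u_0)+2L\int_0^t\mathbb E\,TV(u(s))\,ds\Big).
$$

The integral is finite by the energy bound. Divide by $|z|$ and let $z\to0$ along each axis. The lemmas of Fatou and Gronwall give $\mathbb E\,TV(u(t))\le C$.

*Time increments.* Let $\chi_\nu$ be a standard mollifier of radius $\nu$, and let $\tilde u=\chi_\nu*u$. Then $d\tilde u=G\,dt+\chi_\nu*g(u)\,dW$, where
$$
G=\chi_\nu*\big(\nu\Delta u-a(t,x,u)\cdot\nabla u+\beta(u)\big).
$$
The preceding bounds give $\mathbb E\|G(t)\|_1\le C$. Doob's inequality, applied at each $x$, then yields

$$
\mathbb E\,\Big\|\sup_{t_n\le s\le t_{n+1}}|\tilde u(s)-\tilde u(t_n)|\,\Big\|_1\le C\sqrt\tau .
$$

Let $M=\int_{t_n}^t\big(g(u(s))-g(u(t_n))\big)dW_s$. The Burkholder–Davis–Gundy inequality at each $x$ gives

$$
\mathbb E\|M\|_1\le C\,\mathbb E\int_{\mathbb D}\Big(\int_{t_n}^t|u(s)-u(t_n)|^2ds\Big)^{1/2}dx .
$$

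Split $u(s)-u(t_n)$ into $(u-\tilde u)(s)$, $\tilde u(s)-\tilde u(t_n)$ and $(\tilde u-u)(t_n)$. These contribute at most $C\sqrt\nu$, $C\tau$ and $C\nu$, respectively. For the first we used $\|u-\tilde u\|_2\le\nu\|\nabla u\|_2$ and the energy bound. So $\mathbb E\|M\|_1\le C\tau$.

Finally,
$$
\chi_\nu*\big[u(t)-\psi_t(u(t_n))\big]=\int_{t_n}^tG\,ds-(t-t_n)\,\chi_\nu*\beta(u(t_n))+\chi_\nu*M .
$$
The right side has expected $L^1$ norm at most $C\tau$. The bracket has expected total variation at most $C$, so removing the mollifier costs at most $C\nu$. ∎

Set $z^n=\tau A_nU^n$ for the explicit scheme and $z^n=0$ for the implicit scheme. We claim that

$$
\|z^n\|_1\le V_n(U^{n+\iota}),\qquad\max_n\mathbb E\|U^n\|_2^2+\sum_n\mathbb E\|z^n\|_2^2\le C. \tag{6.1}
$$

The first bound holds because $\tau\le h_K$ in the explicit case. For the second, apply Lemma 4 with $\phi=2\xi$ and use $\operatorname{Var}X_K\ge\theta(\bar w_K-w_K)^2$. This gives
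$$
\|w+sA_nw\|_2^2+\theta\|sA_nw\|_2^2\le\|w\|_2^2 .
$$
Take $s=\tau$ in the explicit case, and use (3.1) in the implicit case. Since the Brownian increment is centred and independent of $U^n$, we obtain
$$
\mathbb E\|U^{n+1}\|_2^2+\theta\,\mathbb E\|z^n\|_2^2\le(1+C\tau)\,\mathbb E\|U^n\|_2^2+C\tau .
$$
This proves (6.1).

### 6.2. The doubled functional

In case (T), let $\delta=\varepsilon$ and $\eta=\eta_\delta$. In case (R), let $\delta=0$ and $\eta=|\cdot|$. Write $\iint$ for integration over $(x,y)\in\mathbb D\times\mathbb R^d$. By periodicity, this equals integration over $\mathbb R^d\times\mathbb D$. The kernel $\rho$ is evaluated at $x-y$. Define

$$
\Phi(w,v)=\iint\rho\;\eta\big(w(x)-v(y)\big),\qquad
Q(t;w,v)=\iint\nabla\rho\cdot\mathbf q\big(t,y;w(x),v(y)\big),
$$

where

$$
\mathbf q(t,y;r,r')=\int_{r'}^r\eta'(r-\xi)\,a(t,y,\xi)\,d\xi .
$$

The function $\mathbf q$ is $L$-Lipschitz in each of $r,r'$ and vanishes when $r=r'$. From $\|v(\cdot+z)-v\|_1\le|z|\,TV(v)$ we get

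$$
\big|\Phi(w,v)-\|w-v\|_1\big|\le\delta+d\varepsilon\,TV(v), \tag{6.2}
$$

$$
\iint\Big(1+\frac{|x-y|}\varepsilon\Big)\rho\,|w(x)-v(y)|\le C\big(\|w-v\|_1+\varepsilon\,TV(v)\big). \tag{6.3}
$$

**Lemma 10.** Let $w$ be a grid function, $v\in BV(\mathbb D)$, $s$ admissible, and $t\in[t_n,t_{n+1}]$. Then

$$
\frac{\Phi(w+sA_nw,v)-\Phi(w,v)}s\le Q(t;w,v)+C\Big(\|w-v\|_1+\varepsilon\,TV(v)+\mathcal N(w)+\frac{V_n(w)}\varepsilon\Big).
$$

*Proof.* Let $\phi(x,\xi)=\int\rho(x-y)\,\eta'(\xi-v(y))\,dy$. It is nondecreasing in $\xi$ and $1/\varepsilon$-Lipschitz in $x$. By Jensen's inequality,

$$
\Phi(\bar w,v)-\Phi(w,v)=\sum_K|K|\int_{w_K}^{\bar w_K}\phi_K\,d\xi\le\sum_K|K|\,\mathsf E\!\int_{w_K}^{X_K}\phi_K\,d\xi .
$$

Apply Lemmas 4 and 7(b). The main term is

$$
\iint\nabla\rho\cdot\int_c^{w(x)}\eta'(\xi-v(y))\,a^n(x,\xi)\,d\xi .
$$

We may replace $c$ by $v(y)$, because $\int_{\mathbb R^d}\nabla\rho(x-y)\cdot a^n(x,\xi)\,dx=0$. Next replace $a^n(x,\xi)$ by $a(t,y,\xi)$. They differ by at most $L(\tau+|x-y|)$, so (6.3) bounds the error.

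Finally, suppress $(t,y)$ and let $r>r'$. Then

$$
\int_{r'}^r\eta'(\xi-r')a(\xi)\,d\xi-\mathbf q(r,r')=\int_0^{r-r'}(\eta'(\xi)-1)\big(a(r'+\xi)-a(r-\xi)\big)\,d\xi .
$$

This has modulus at most $L\delta|r-r'|$. The case $r<r'$ is symmetric. Since $\delta\le\varepsilon$, (6.3) bounds this error too. ∎

We also need to know how $\mathbf q$ changes under the noise. With $\gamma=\tau+|W_t-W_{t_n}|$, we claim that

$$
\big|\mathbf q(t,y;\psi_t(r),\psi_t(r'))-\mathbf q(t_n,y;r,r')\big|\le C\gamma\,|r-r'| . \tag{6.4}
$$

The first term equals
$$
\int_{r'}^r\eta'\big(\psi_t(r)-\psi_t(\xi)\big)\,a(t,y,\psi_t(\xi))\,\psi_t'(\xi)\,d\xi .
$$
This substitution does not require $\psi_t$ to be monotone. We have $|\psi_t'-1|\le L\gamma$. By (A1) and (A2), $|a(t,y,\psi_t(\xi))-a(t_n,y,\xi)|\le2L\gamma$. It remains to check that

$$
\big|\eta'(\psi_t(r)-\psi_t(\xi))-\eta'(r-\xi)\big|\le4L\gamma .
$$

This is trivial in case (R), and also if $L\gamma>\frac12$. Otherwise, the left side vanishes for $|r-\xi|\ge2\delta$, and is at most $(2/\delta)L\gamma|r-\xi|$ for $|r-\xi|<2\delta$. This proves (6.4).

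### 6.3. Conclusion

Put

$$
e_n=\mathbb E\|U^n-u(t_n)\|_1,\qquad\Phi_n=\mathbb E\,\Phi(U^n,u(t_n)),\qquad Q_n=\mathbb E\,Q(t_n;U^n,u(t_n)),
$$

$$
r_n=\varepsilon+\mathbb E\,\mathcal N(U^{n+\iota})+\varepsilon^{-1}\,\mathbb E\big[V_n(U^{n+\iota})+\|z^n\|_2^2\big].
$$

By (5.5), (6.1) and $\tau\le\varepsilon^2$,

$$
\sum_n\tau r_n\le C\varepsilon . \tag{6.5}
$$

On $[t_n,t_{n+1}]$, consider the grid process $w(t)=\psi_t(U^n)+z^n$. It satisfies $dw=\beta(U^n)\,dt+g(U^n)\,dW$. We have

$$
\Big[\mathbb E\,\Phi(w(t),u(t))\Big]_{t_n}^{t_{n+1}}\le\int_{t_n}^{t_{n+1}}\mathbb E\big[-Q(t;w(t),u(t))+I_1+I_2+I_3\big]\,dt . \tag{6.6}
$$

In case (R), $I_1=I_2=I_3=0$. Then (6.6) is Kružkov's entropy inequality with the constant $w_K$ and the test function $\int_K\rho(x-\cdot)\,dx$, summed over $K$.

In case (T), apply Itô's formula to $\eta(w_K-u)$ with the same test function, and discard the nonpositive term $-\nu\iint\rho\,\eta''|\nabla u|^2$. This gives (6.6) with

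$$
I_1=\frac\nu\varepsilon\,TV(u(t)),\qquad I_2=\iint\rho\,\big|\beta(U^n(x))-\beta(u(t,y))\big|,
$$

$$
I_3=\frac12\iint\rho\;\eta''\big(w(t,x)-u(t,y)\big)\,\big|g(U^n(x))-g(u(t,y))\big|^2 .
$$

Lemma 9 and (6.3) give $\mathbb E[I_1+I_2]\le C(e_n+\varepsilon)$. Since $\eta''\le2/\varepsilon$ and $\eta''$ is supported in $[-\varepsilon,\varepsilon]$,

$$
\mathbb E\,I_3\le C\Big(\varepsilon+\frac{\mathbb E\|w(t)-U^n\|_2^2}\varepsilon\Big)\le C\Big(\varepsilon+\frac{\tau+\mathbb E\|z^n\|_2^2}\varepsilon\Big)\le Cr_n .
$$

We now treat the term $Q$, in both cases. The Lipschitz continuity of $\mathbf q$, Lemma 9 and (6.1) give

$$
\mathbb E\big|Q(t;w(t),u(t))-Q\big(t;\psi_t(U^n),\psi_t(u(t_n))\big)\big|\le\frac C\varepsilon\big(\mathbb E\|z^n\|_1+\tau\big)\le Cr_n .
$$

The variable $\gamma$ is independent of $(U^n,u(t_n))$, and $\mathbb E\gamma\le2\varepsilon$. So (6.4) and (6.3) give

$$
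\mathbb E\big|Q\big(t;\psi_t(U^n),\psi_t(u(t_n))\big)-Q(t_n;U^n,u(t_n))\big|\le C(e_n+\varepsilon).
$$

Consequently,

$$
\Big[\mathbb E\,\Phi(w(t),u(t))\Big]_{t_n}^{t_{n+1}}\le-\tau Q_n+C\tau(e_n+r_n). \tag{6.7}
$$

It remains to add the flux step of the scheme.

* For the explicit scheme, $w(t_n)=U^n+\tau A_nU^n$ and $w(t_{n+1})=U^{n+1}$. Apply Lemma 10 to $(U^n,u(t_n))$ with $s=\tau$ and $t=t_n$.
* For the implicit scheme, $w(t_n)=U^n$ and $w(t_{n+1})=U^{n+1}-\tau A_nU^{n+1}$. Apply (3.1) and Lemma 10 to $(U^{n+1},u(t_{n+1}))$ with $t=t_{n+1}$.

Adding the result to (6.7), we find in both cases that

$$
\Phi_{n+1}-\Phi_n\le\tau(Q_{n+\iota}-Q_n)+C\tau(e_n+e_{n+\iota}+r_n).
$$

The $Q$ terms vanish or telescope. By (6.3), $\tau|Q_n|\le C\sqrt\tau\,(e_n+\varepsilon)$. Sum over $n<k$, and use (6.2), (6.5) and the bound $e_0\le C\varepsilon$ from Lemma 7(c). This gives

$$
e_k\le C\varepsilon+C\sqrt\tau\,e_k+C\tau\sum_{n<k}e_n .
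$$

For $\tau_0$ small, Gronwall's lemma yields $\max_ke_k\le C\varepsilon$. With Lemma 9, we obtain

$$
\mathbb E\|u(t)-U^n\|_1\le C\varepsilon\qquad\text{whenever }|t-t_n|\le\tau . \tag{6.8}
$$

This proves Theorem 2 in case (R).

In case (T), (6.8) holds for every $u^\nu$ with $\nu\le\tau^2$, with the same $U^n$ and the same $C$. Cubic meshes with a Lax–Friedrichs flux provide schemes with fixed $\Gamma,\Lambda,\theta$ and arbitrarily small $\varepsilon$. Hence $(u^\nu)$ is Cauchy in $C([0,T];L^1(\Omega\times\mathbb D))$ as $\nu\to0$. Returning to the given scheme and letting $\nu\to0$ in (6.8) completes the proof. ∎
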